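# Smoothing algebraic cycles in codimension three, and strong smoothing below the middle dimension

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X$ be a smooth, projective, geometrically connected variety of dimension $n$ over an infinite field $k$. Fix a very ample line bundle $\mathcal O(1)$, with class $h$. Let $0\le d<n$ and $c=n-d$.

A class in $\mathrm{CH}_d(X)$ is *smoothable* if it is an integral combination of classes of smooth subvarieties. It is *strongly smoothable* if these can be chosen transverse to any finitely many given smooth subvarieties.

### Previous results

In characteristic $0$, the following is known.

- Hironaka [Hi] proved smoothability when $d\le 3$ and $2d<n$. Kleiman [Kl] proved that $(c-1)!\,z$ is smoothable for every class $z$ when $2d\le n+1$, and proved strong smoothability with rational coefficients in that range. Together these results settle $n\le5$.
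- Kollár and Voisin [KV, Theorems 1.2 and 1.6] proved smoothability whenever $2d<n$. They deduced it from a structure theorem: every class is a flat pushforward of products of divisors. Huang [Hu] extended both results to algebraic cobordism.
- Smoothability fails in general for $(d,n)=(4,6)$, by Benoist–Debarre [BD]. It also fails for $n=2d$ and infinitely many $d$, starting with $d=6$, by Benoist [B1].

Kollár [Ko, Theorem 39] extended the Kollár–Voisin smoothing theorem to infinite perfect fields of characteristic $p\ge c$.

Three questions were left open and, to my knowledge, have remained so.

1. Are $3$-cycles on sixfolds smoothable? This is the first open case of the middle dimension [B2, Introduction].
2. Are Chow groups generated by normal subvarieties [B2, Introduction]?
3. Are integral cycles strongly smoothable when $2d<n$? The paper [KV] proves this for abelian varieties and notes that its results do not give the general case.

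### New results

We answer all three questions affirmatively. In the next four statements, $k$ has characteristic $0$ and $z\in \mathrm{CH}_d(X)$ is arbitrary.

**Theorem A.** *Let $1\le d<n$. Then $z=[V]-mh^c$ for some integer $m$ and some geometrically integral, normal, Cohen–Macaulay subvariety $V\subset X$ with*
$$\dim \operatorname{Sing}V\le d-4 .$$

No inequality between $d$ and $c$ is assumed. By [BD], the bound $d-4$ cannot be replaced by $d-5$ in general.

**Corollary.** *The group $\mathrm{CH}_d(X)$ is generated by smooth subvarieties if $2d<n$ or if $d\le3$. In particular, $3$-cycles on sixfolds are smoothable. Over $\mathbb C$, the only pair $(d,n)$ with $n\le 6$ for which smoothability can fail is $(4,6)$.*

The corollary follows at once from Theorem A and the next result.

**Theorem B.** *Assume $2d<n$. There is an integer $m_0$ with the following property. For every $m\ge m_0$ and all smooth locally closed subvarieties $X_1,\dots,X_l\subset X$, the class $z+mh^c$ is the class of a smooth, possibly disconnected, closed subscheme transverse to every $X_i$. In particular, $z$ is strongly smoothable.*

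**Theorem C.** *For every $r$, there are a smooth connected projective variety $T$, line bundles $L_1,\dots,L_s$ on $T$, and a flat morphism $g:T\to X$ that is smooth outside a closed subset of codimension $\ge r$ in $T$, such that*
$$z=g_*\big(c_1(L_1)\cdots c_1(L_s)\big).$$

Theorem C strengthens the structure theorem of [KV]. Its proof does not use their "cbs resolution theorem".

In any characteristic, call a class *admissible* if it is an integral combination of classes $f_*[Y]$, where $f:Y\to X$ is a morphism from a projective local complete intersection (lci) $k$-scheme of pure dimension $d$. In characteristic $0$, every class is admissible by resolution of singularities.

**Theorem D.** *Over an infinite field of characteristic $p>0$, Theorems A, B and C hold for every admissible class. Admissible classes include:*

- *the classes of all lci subschemes;*
- *the class $p^vz$ for every $z$, where $p^v$ is the $p$-part of $(c-1)!$;*
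- *all classes, if $d\le3$ and $k$ is perfect.*

We do not settle the middle dimension for $d\ge4$, or whether $g$ can be chosen smooth everywhere [KV, Question 1.11]. Nor do we prove that every class is admissible in characteristic $p$.

### Methods and credit

Kollár and Voisin blow up a graph once to treat hypersurfaces [KV, Proposition 3.7]. We observe that a blow-up of this kind raises the codimension of the critical locus of any morphism, so that it can be iterated.

For Theorem A, we apply Kleiman's syzygy method on a singular complete intersection of dimension $d+2$, using classical Bourbaki sequences. When $c=3$, the two branches at a double point of the cycle give opposite spinor modules, which we cancel against a sheaf with smaller support. This step is inspired by the Thomason–Trobaugh extension theorem for perfect complexes [TT]. The use of alterations in this problem is due to Kollár [Ko].

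### Conventions

From now on $k$ has arbitrary characteristic, and we prove Theorems A, B and C for admissible $z$.

Genericity conditions are checked over $\bar k$. This suffices because, for a finite-dimensional $k$-vector space $\Gamma$, every nonempty Zariski open subset of $\Gamma\otimes\bar k$ meets $\Gamma$. "Sing" denotes the non-smooth locus. A set of negative dimension is empty.

We use Riemann–Roch without denominators [Fu, Example 15.3.1]. If a coherent sheaf $\mathcal M$ on a smooth quasi-projective variety has support of codimension $\ge j\ge1$, and $[\mathcal M]_j$ is its codimension $j$ cycle, then
$$c(\mathcal M)=1+(-1)^{j-1}(j-1)!\,[\mathcal M]_j+(\text{terms of codimension}>j).\tag{1}$$

## 2. Raising the codimension of the critical locus

Let $f:Y\to X$ be a morphism with $Y$ of pure dimension. Let $C(f)\subset Y$ be the closed set where $f$ is not smooth. Put $\kappa(f)=\dim Y-\dim C(f)\geq 0$, with $\kappa(f)=\infty$ if $f$ is smooth.

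A *presentation* of $z$ is an expression
$$z=f_*\big(c_1(L_1)\cdots c_1(L_s)\cap[Y]\big),$$
where $Y$ is projective and lci of pure dimension $d+s$, and the $L_i$ are line bundles on $Y$.

Every admissible class $z=\sum n_i f_{i*}[Y_i]$ has a presentation. Take $Y=\bigsqcup_i Y_i\times\mathbb P^1$, with the single line bundle that equals $\mathcal O_{\mathbb P^1}(n_i)$ on the $i$-th piece.

**Proposition 1.** *If $z$ has a presentation on $f:Y\to X$, then it has one on some $g:T\to X$ with $T$ integral and $\kappa(g)\ge\kappa(f)+1$. If $Y$ is smooth, so is $T$.*

*Proof.* Write each $L_i$ as a difference of very ample line bundles. This gives an embedding $\iota:Y\hookrightarrow M$ in a product of projective spaces such that every $L_i$ extends to $M$. Embed $Y$ in $P=X\times M$ by $(f,\iota)$. Since $Y$ is lci and $P$ is smooth, this is a regular embedding, of constant codimension $e\ge n\ge 1$.

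Let $\tau:T\to P$ be the blow-up of $Y$, and let $g=\mathrm{pr}_X\circ\tau$. The scheme $T$ is integral of dimension $\dim Y+e$, and it is smooth if $Y$ is. It is always lci. Indeed, if the regular sequence $a_1,\dots,a_e$ defines $Y$ locally, a standard chart of $T$ is cut out in $P\times\mathbb A^{e-1}$ by the $e-1$ equations $a_j=u_ja_1$.

The exceptional divisor $E$ is a $\mathbb P^{e-1}$-bundle over $Y$, and $-E|_E$ is its relative hyperplane class. Hence $\tau_*\big((-E)^{e-1}E\cap[T]\big)=[Y]$. The projection formula gives the presentation
$$z=g_*\big(c_1(L_1)\cdots c_1(L_s)\,(-E)^{e-1}E\cap[T]\big).$$

Outside $C(f)\subset Y\subset P$, both $P$ and $Y$ are smooth over $X$. The blow-up of a smooth $X$-scheme along a smooth $X$-subscheme is smooth over $X$. Therefore $C(g)\subset\tau^{-1}(C(f))$, and
$$\dim C(g)\le \dim C(f)+e-1=\dim T-\kappa(f)-1. \qquad\square$$

By iteration, every admissible class has presentations with $\kappa$ arbitrarily large.

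## 3. General representatives

Call a class *basic* if it has a presentation on some $g:T\to X$ with $\kappa(g)>d$, in which every $L_i$ is a tensor product of three very ample line bundles. Call a class *positive* if it is a finite sum of basic classes.

Every line bundle is a difference of two such triple products. So Proposition 1 gives:
$$\text{every admissible class is a difference of two positive classes.}\tag{2}$$

**Proposition 2.** *Let $z$ be positive, and let $X_1,\dots,X_l\subset X$ be smooth and locally closed. Then $z=\nu_*[\widetilde Z]$, where $\widetilde Z$ is smooth and projective of pure dimension $d$, and $\nu:\widetilde Z\to X$ has the following properties.*

1. *The locus where $d\nu$ is not injective has dimension $\le d-c-1$.*
2. *If $t_1\ne t_2$ have the same image $x$, then the images of $d\nu_{t_1}$ and $d\nu_{t_2}$ span $T_xX$. Thus $(\widetilde Z\times_X\widetilde Z)\setminus\Delta$ is empty or smooth of pure dimension $d-c$.*
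3. *The triples of distinct points with the same image form a set of dimension $\le d-2c$.*
4. *The map $\nu$ is transverse to every $X_i$.*

*Proof.* Let $g:T=\bigsqcup T_\alpha\to X$ be the disjoint union of the presentations of the basic summands of $z$. Let $\mathcal H$ be the vector bundle that restricts on each $T_\alpha$ to the direct sum of its line bundles. Its rank there is $\dim T_\alpha-d$.

Put $\Gamma=H^0(T,\mathcal H)$ and $U=T\setminus C(g)$. Because the line bundles are triple products of very ample ones, elements of $\Gamma$ take arbitrary values at any three distinct points, and arbitrary $1$-jets at any two.

Let $\widetilde Z$ be the zero scheme of a general $\sigma\in\Gamma$, and let $\nu=g|_{\widetilde Z}$. On each $T_\alpha$, the dimension of the critical locus is less than the rank of $\mathcal H$. So $\widetilde Z\subset U$. By Bertini, $\widetilde Z$ is smooth of pure dimension $d$, and $\nu_*[\widetilde Z]=z$.

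For $j\le3$, consider the tuples $(\sigma,t_1,\dots,t_j)$ in which the $t_i\in U$ are distinct zeros of $\sigma$ lying in one fibre of $g$. Since $g|_U$ is smooth, these tuples form a variety of dimension at most
$$\dim\Gamma+jd-(j-1)n.$$
Taking $j=3$ proves property 3.

Now let $j\le 2$ and fix the points $t_i$. Among the sections vanishing at these points, consider the open set on which each $d\sigma_{t_i}$ is surjective. The map $\sigma\mapsto(\ker d\sigma_{t_i})_i$ from this open set to $\prod_i\mathrm{Gr}(d,T_{t_i}U)$ is smooth. We may therefore count conditions on tangent spaces in these Grassmannians.

For a $d$-plane, meeting the codimension $n$ subspace $\ker dg$ nontrivially imposes at least $n-d+1=c+1$ conditions. This proves property 1.

If property 2 fails, some hyperplane of $T_xX$ contains the images of both tangent spaces. The hyperplane depends on $n-1$ parameters and imposes $2d$ conditions. The resulting incidence variety has dimension at most
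$$\dim\Gamma+(2d-n)+(n-1)-2d<\dim\Gamma.$$
So this does not happen for general $\sigma$.

Finally, suppose $X_i$ has codimension $b\geq 1$. If property 4 fails over $x\in X_i$, some hyperplane containing $T_xX_i$ contains the image of the tangent space. The corresponding count is
$$\dim\Gamma+(d-b)+(b-1)-d<\dim\Gamma .\qquad\square$$

The next proof uses an argument of Kleiman [Kl].

**Proposition 3.** *If $z$ is admissible, then $z+mh^c$ is positive for some integer $m$.*

*Proof.* Let $Y\subset X$ be integral of dimension $d$. Choose $j\ge n$ and an exact sequence
$$0\to\mathcal E\to F_{j-1}\to\dots\to F_0\to\mathcal O_Y\to0,$$
where the $F_i$ are direct sums of line bundles $\mathcal O(a)$. Then $\mathcal E$ is locally free. After adding trivial summands, we may assume that its rank $\rho$ is positive. In $K_0(X)$,
$$[\mathcal E]=(-1)^j[\mathcal O_Y]+\sum\pm[\mathcal O(a_i)].$$

For $t\gg0$, the tautological class $\xi$ on the bundle of quotient lines $\pi:\mathbb P(\mathcal E(t))\to X$ is very ample. The class $\pi_*\xi^{\rho-1+c}$ is the codimension $c$ part of the inverse of the total Chern class of $\mathcal E(t)^\vee$. By (1),
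$$\pi_*\xi^{\rho-1+c}\equiv(-1)^j(c-1)!\,[Y]\pmod{\mathbb Zh^c}.\tag{3}$$

Replacing $\xi$ by $3\xi$ gives a basic class, and both parities of $j$ are allowed. Taking sums and common multiples, we conclude that for every $y\in\mathrm{CH}_d(X)$ there are integers $N\ge1$ and $m$ such that $Ny+mh^c$ is positive.

By (2), write $z=z_1-z_2$ with $z_1,z_2$ positive, and apply this to $y=-z_2$. Then
$$z+mh^c=z_1+(N-1)z_2+(-Nz_2+mh^c)$$
is positive. $\square$

**Proof of Theorem B.** Choose $m_0$ such that $z+m_0h^c$ is positive, and apply Proposition 2. Since $d<c$, the map $\nu$ is unramified and injective on geometric points. It is therefore a closed immersion.

For $m\ge m_0$, add $m-m_0$ general linear sections of $X$ of codimension $c$. They are smooth and transverse to the $X_i$. Since $d<c$, they are disjoint from each other and from $\nu(\widetilde Z)$. $\square$

**Proof of Theorem C.** By (2) and Proposition 2, $z$ is a combination of classes $f_*[Y]$ with $Y$ smooth and projective. So it has a presentation on a smooth variety.

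Iterating Proposition 1 gives a presentation on a smooth connected $T$ with $\kappa(g)\ge\max(r,n)$. Both the smooth part and the critical part of every fibre of $g$ then have dimension at most $\dim T-n$. Since $T$ and $X$ are smooth, $g$ is flat. $\square$

**The admissible classes in Theorem D.** Classes of lci subschemes are admissible by definition.

Let $Y\subset X$ be integral of dimension $d$. The integers $N$ for which $N[Y]$ is admissible form an ideal. By (3) and Bertini, this ideal contains $(c-1)!$. By Gabber's theorem [ILO, Exposé X, Theorem 2.1], for every prime $\ell\neq p$ there is a projective alteration $Y'\to Y$ of degree prime to $\ell$ with $Y'$ regular, hence lci. So the ideal contains $p^v$.

Finally, projective varieties of dimension $\le3$ over a perfect field have projective resolutions [CP]. $\square$

It remains to prove Theorem A.

## 4. Modules over a node

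We recall some facts from [Bu]. Let $R$ be a complete Gorenstein local ring, and put $D_{\rm sg}(R)=D^b(R)/\mathrm{Perf}(R)$.

- The category $D_{\rm sg}(R)$ is equivalent to the stable category of maximal Cohen–Macaulay (MCM) modules. Two MCM modules are isomorphic in it exactly when they become isomorphic after adding free summands.
- The Krull–Schmidt theorem holds for finitely generated $R$-modules, and hence in $D_{\rm sg}(R)$.
- For MCM modules $F$ and $G$, one has $\operatorname{Ext}^1_R(G,F)=\operatorname{Hom}_{D_{\rm sg}(R)}(G,F[1])$.

Let $(A,\mathfrak m)$ be a power series ring over $\bar k$, and let $x_1,x_2,x_3,y_1,y_2,y_3$ be part of a regular system of parameters. Put
$$q=x_1y_1+x_2y_2+x_3y_3,\qquad R=A/(q),$$
$$\Phi=\begin{pmatrix}0&y_3&-y_2&x_1\\-y_3&0&y_1&x_2\\y_2&-y_1&0&x_3\\-x_1&-x_2&-x_3&0\end{pmatrix}.$$
The Pfaffian of $\Phi$ is $q$. Let $\Phi'$ be obtained from $\Phi$ by exchanging $x$ and $y$. Then $\Phi\Phi'=\Phi'\Phi=-q\cdot\mathrm{Id}$.

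Let $S,S'\subset R^4$ be the images of $\Phi,\Phi'$. By the theory of matrix factorizations [Ei], they are MCM modules without free summands, and there are exact sequences
$$0\to S'\to R^4\xrightarrow{\Phi} S\to0,\qquad 0\to S\to R^4\xrightarrow{\Phi'}S'\to0.\tag{4}$$
We write $(x)$ for $(x_1,x_2,x_3)$, and similarly for $(y)$.

**Lemma 4.**

(a) *The module $S$ has rank $2$. In $D_{\rm sg}(R)$ we have $S[2]\cong S$, $A/(x)\cong S[1]$ and $A/(y)\cong S$.*

(b) *If $\sigma\in S\setminus\mathfrak mS$, then $S/R\sigma$ is isomorphic to a height $2$ ideal $I\subset R$ such that $R/I$ is regular.*

(c) *Let $J\subset(x,y)$ be an ideal of $A$ that contains $q$ and is generated by four elements with independent linear parts. Then $A/J\cong S\oplus S[1]$ in $D_{\rm sg}(R)$.*

*Proof.* (a) By (4), the module $S/R\Phi e_4$ is the quotient of $R^3$ by the Koszul relations of $x_1,x_2,x_3$ and the vector $(y_1,y_2,y_3)$. This is a presentation of $(x)/(q)=(x)R$. So there is an exact sequence
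$$0\to R\xrightarrow{\Phi e_4}S\to(x)R\to0.\tag{5}$$
Thus $S$ has rank $2$, and $A/(x)\cong S[1]$. By symmetry, $A/(y)\cong S'[1]$. Finally, (4) gives $S\cong S'[1]$ and $S'\cong S[1]$.

(b) Write $\sigma=\Phi\gamma e_4$ with $\gamma\in SL_4(A)$. The matrix $\widetilde\Phi=\gamma^{T}\Phi\gamma$ is alternating, has Pfaffian $q$, and its entries generate $(x,y)$. So it has the same shape as $\Phi$, for new parameters $\tilde x,\tilde y$. The map $\gamma^T$ identifies $(S,\sigma)$ with $(\operatorname{im}\widetilde\Phi,\widetilde\Phi e_4)$. By (5), $S/R\sigma\cong(\tilde x)R$.

(c) Put $P=S\oplus S[1]$. Since $S\cong A/(y)$ in $D_{\rm sg}(R)$, each $y_i$ acts as zero on $S$ and its shifts in that category. The sequence $y_3,y_2,y_1$ is regular on $A/(x)$. Taking successive cones of these zero maps gives
$$A/(x,y_3)\cong P,\qquad A/(x,y)\cong P^{\oplus4}.\tag{6}$$
By Krull–Schmidt, the isomorphism class of $P$ therefore depends only on $R$ and on the ideal $(x,y)$.

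Choose generators $w_1,\dots,w_6$ of $(x,y)$ such that $J=(w_3,\dots,w_6)$. Then $q\in J\cap(w)^2=J\cdot(w)$. Hence
$$q=w_1\ell_1+w_2\ell_2+Q,$$
where $\ell_1,\ell_2$ are linear forms and $Q$ is a quadratic form in $w_3,\dots,w_6$, with coefficients in $A$.

The quadratic part of $q$ is nondegenerate in these six variables. So the coefficient vectors of $\ell_1,\ell_2$ are independent modulo $\mathfrak m$. After changing the generators of $J$, we may assume $\ell_1=w_3$ and $\ell_2=w_4$.

Absorb the terms of $Q$ that involve $w_3$ or $w_4$ by modifying $w_1$ and $w_2$. What remains is a binary form in $w_5,w_6$ with unit discriminant, which splits by Hensel's lemma. We arrive at
$$q=w_1w_3+w_2w_4+w_5w_6,\qquad J=(w_3,w_4,w_5,w_6).$$
Now apply (6) to the parameters $x'=(w_3,w_4,w_5)$ and $y'=(w_1,w_2,w_6)$. They generate the same ideal $(x,y)$, so $A/J\cong P$. $\square$

**Lemma 5.** *Let $F,G$ be MCM $R$-modules with $G\cong F[1]$ in $D_{\rm sg}(R)$. There is a nonempty Zariski open subset of $\operatorname{Ext}^1_R(G,F)\otimes_R\bar k$ such that every extension $0\to F\to E\to G\to0$ whose class maps into it has $E$ free.*

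*Proof.* The module $E$ is free exactly when $\operatorname{Tor}_1(E,\bar k)=0$. This means that the connecting map $\operatorname{Tor}_2(G,\bar k)\to\operatorname{Tor}_1(F,\bar k)$ is surjective and that $\operatorname{Tor}_1(G,\bar k)\to F\otimes\bar k$ is injective. These maps depend $R$-linearly on the extension class. So freeness is an open condition on the class modulo $\mathfrak m$.

An isomorphism $G\to F[1]$ defines an extension whose middle term is MCM and zero in $D_{\rm sg}(R)$, hence free. So the open set is nonempty. $\square$

## 5. Proof of Theorem A

We need a standard form of Bertini's theorem; compare [Kl].

**Lemma 6.** *Let $\mathcal B$ be a vector bundle of rank $b$ on a smooth variety $Q$. Let $\Gamma$ be a finite-dimensional space of sections that generates the $1$-jets of $\mathcal B$ at every point. Take $a\le b$ general elements of $\Gamma$. Then the locus where they have rank $\le a-2$ has codimension at least $2(b-a+2)$. Outside this locus, their degeneracy scheme is empty or smooth of codimension $b-a+1$.*

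*Proof.* Matrices of rank $a-i$ form a smooth stratum of codimension $i(b-a+i)$. At a given point of $Q$, the $1$-jets that meet a stratum non-transversally have codimension at least $\dim Q+1$. So a general tuple of sections is transverse to all strata. $\square$

In our applications, the jet hypothesis holds because the sections come from a globally generated sheaf twisted by $\mathcal O(1)$.

If $c=1$, Theorem A follows by applying Bertini's theorem to the very ample class $z+mh$, for $m\gg0$. So assume $c\ge2$.

By Proposition 3 we may assume that $z$ is positive. Write $z=\nu_*[\widetilde Z]$ as in Proposition 2, and define:

- $Z$, the scheme-theoretic image of $\nu$, and $\mathcal M=\nu_*\mathcal O_{\widetilde Z}$;
- $\Sigma\subset Z$, the scheme-theoretic image of $(\widetilde Z\times_X\widetilde Z)\setminus\Delta$;
- $B\subset Z$, the closure of the image of the non-immersive points and the triple points.

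Then $\dim\Sigma\le d-c$ and $\dim B\le d-c-1$. Over the complement of $B\cup\Sigma$, the map $\nu$ is a closed immersion. Along $\Sigma\setminus B$, the scheme $Z$ has two smooth transverse branches. The $d$-cycle of $\mathcal M$ is $[Z]=z$.

### Step 1. A complete intersection of dimension $d+2$

We construct a closed subscheme $D\subset X$ of dimension $\le d-1$, and a complete intersection $W\supset Z\cup D$ of $c-2$ hypersurfaces cut out by sections of powers of $\mathcal O(1)$. They will have the following property.

> We have $\dim\operatorname{Sing}W\le d-3$. Each $(d-3)$-dimensional component of $\operatorname{Sing}W_{\bar k}$ contains a *marked* closed point $o$ such that $\widehat{\mathcal O}_{W_{\bar k},o}$ is a ring $R=A/(q)$ as in Section 4, and one of the following holds.
>
> **Type I:** $\widehat{\mathcal M}_o=A/(x)$ and $o\notin D$.
>
> **Type II:** $\widehat{\mathcal M}_o=A/(x)\oplus A/(y)$, and $\widehat{\mathcal O}_{D,o}=A/J$ with $J$ as in Lemma 4(c).

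If $c=2$, take $W=X$ and $D=\emptyset$. Now assume $c\ge3$, so that $\dim B\le d-4$.

*Choice of $D$.* If $\dim\Sigma\le d-4$, take $D=\emptyset$. This covers all cases with $c\ge4$.

Otherwise $c=3$. Mark a point $o\notin B$ on each $(d-3)$-dimensional component of $\Sigma_{\bar k}$. In $A=\widehat{\mathcal O}_{X_{\bar k},o}$, choose parameters such that the two branches of $Z$ have ideals $(x)$ and $(y)$. Then $Z$ has ideal $(x)\cap(y)=(x)(y)$, and $\Sigma$ has ideal $(x,y)$.

Let $D$ be the intersection of four general hypersurfaces of large degree containing $\Sigma$. Outside $\Sigma$, it is smooth of dimension $d-1$ and meets $Z$ in dimension $\le d-4$.

At $o$, the four equations are obtained from $(x_1,x_2,x_3,y_1,y_2,y_3)$ by a $4\times6$ matrix over $A$ with general constant term. The kernel of this matrix is a rank $2$ summand of $A^3\oplus A^3$, and both of its projections to $A^3$ are split injective. So, after separate $A$-linear changes of $x$ and of $y$, the ideal of $D$ is
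$$J=(x_1-y_1,\ x_2-y_2,\ x_3,\ y_3).$$
In particular, the completed ideal of $Z\cup D$ contains
$$x_1y_2-x_2y_1+x_3y_3.\tag{7}$$

*Choice of $W$.* Let $W$ be cut out by general sections $f_1,\dots,f_{c-2}$ of $(\mathcal I_Z\cap\mathcal I_D)(t)$, with $t\gg0$. Outside $Z\cup D$, it is smooth of dimension $d+2$. Since $\dim(Z\cup D)\le d$, it is a complete intersection. We now examine its singularities along $Z\cup D$.

At a marked point of $\Sigma$, the equation of $W$ is $\sum a_{ij}x_iy_j$ with $a_{ij}\in A$. By (7) and generality, the matrix $(a_{ij})$ is invertible. An $A$-linear change of $y$ shows that the point has type II.

Along $D\setminus Z$, the hypersurface $W$ is singular where a general section of the rank $4$ twisted conormal bundle of $D$ vanishes. This locus has dimension $\le d-5$.

On the smooth variety $Z^\circ=Z\setminus(B\cup\Sigma\cup D)$, apply Lemma 6 to the $c-2$ sections $df_i$ of the rank $c$ twisted conormal bundle. Outside a set of dimension $\le d-8$, the singular points of $W$ on $Z^\circ$ are those where the $df_i$ have rank exactly $c-3$. At these points the degeneracy scheme is smooth of dimension $d-3$.

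At such a point, $c-3$ of the $f_i$ define a smooth germ containing $Z$. In its completed local ring $A$, write $(x_1,x_2,x_3)$ for the ideal of $Z$, and $\sum x_iy_i$ for the remaining equation. The degeneracy scheme has ideal $(x,y)$. Since it is smooth of codimension $3$ in $Z$, the six elements $x_i,y_i$ are part of a regular system of parameters. So the point has type I. Mark one such point on each $(d-3)$-dimensional component of $\operatorname{Sing}W_{\bar k}$ that meets $Z^\circ$.

All the remaining loci have dimension $\le d-4$. This proves the required property.

The complete intersection $W$ is geometrically connected, and its singular locus has codimension $\ge5$. It is therefore geometrically integral, normal and Gorenstein. Write $W^\circ$ for its smooth locus.

### Step 2. Cancelling the double points

Fix an odd integer $j\ge\dim W$. Resolve $\mathcal M$ and $\mathcal O_D$ on $W$ by direct sums of line bundles $\mathcal O_W(a)$. Let $\mathcal F$ and $\mathcal G$ be the respective $j$-th syzygy sheaves. They are MCM, and hence locally free on $W^\circ$.

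Taking a $j$-th syzygy is the shift $[-j]$ in $D_{\rm sg}$. So Lemma 4 gives the following.

- At a marked point of type I, $\widehat{\mathcal F}_o\cong S$ in $D_{\rm sg}(R)$, and $\widehat{\mathcal G}_o$ is free.
- At a marked point of type II, both modules are isomorphic to $S\oplus S[1]$ in $D_{\rm sg}(R)$. In particular, $\widehat{\mathcal G}_o\cong\widehat{\mathcal F}_o[1]$.

For $b\gg0$, the sheaf $\mathcal Ext^1(\mathcal G,\mathcal F)(b)$ is globally generated, and $H^2(W,\mathcal Hom(\mathcal G,\mathcal F)(b))=0$. By the local-to-global spectral sequence, the space $\operatorname{Ext}^1(\mathcal G(-b),\mathcal F)$ then generates this sheaf.

Take a general extension
$$0\to\mathcal F\to\mathcal E\to\mathcal G(-b)\to0.$$
The sheaf $\mathcal E$ is MCM. By Lemma 5, it is **free at every marked point of type II**.

After adding trivial summands, we may assume that $\mathcal E$ has rank $r\ge2$. At a marked point of type I the extension splits, and Krull–Schmidt gives
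$$\widehat{\mathcal E}_o\cong S\oplus R^{r-2}.\tag{8}$$

Since $j$ is odd, in $K_0(W^\circ)$ we have
$$[\mathcal E]=-[\mathcal M]-[\mathcal O_D(-b)]+\sum\pm[\mathcal O(a_i)].\tag{9}$$
The supports of $\mathcal M$ and $\mathcal O_D$ have codimension at least $2$ in $W$. Hence $\det(\mathcal E|_{W^\circ})\cong\mathcal O(a)$ for some integer $a$.

### Step 3. The subvariety $V$

For $u\gg0$, choose $r-1$ general sections of $\mathcal E(u)$. By Lemma 6, their degeneracy scheme on $W^\circ$ has codimension $2$. It is smooth outside a set of codimension $\ge6$ in $W^\circ$, that is, of dimension $\le d-4$. The sections give an exact sequence
$$0\to\mathcal O_W^{\,r-1}\to\mathcal E(u)\to\mathcal Q\to0.\tag{10}$$

The sheaf $\mathcal Q$ is invertible in codimension $1$. By the depth lemma, $\operatorname{depth}\mathcal Q_w\ge\dim\mathcal O_{W,w}-1$ at every scheme point $w$. So $\mathcal Q$ is torsion-free of rank $1$.

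Its reflexive hull agrees with $\mathcal O_W(a+ru)$ outside codimension $2$, and hence everywhere, since $W$ is normal. Therefore
$$\mathcal Q=\mathcal I_V(a+ru)$$
for a closed subscheme $V\subset W$ of codimension $\ge2$.

The depth lemma now gives $\operatorname{depth}\mathcal O_{V,w}\ge\dim\mathcal O_{W,w}-2$ for $w\in V$. So $V$ is Cohen–Macaulay of pure dimension $d$. On $W^\circ$, it is the degeneracy scheme of the sections, by the Hilbert–Burch theorem.

At a marked point of type II, $\mathcal E$ is free and the general sections are independent. So $V$ does not contain this point.

At a marked point of type I, use (8). By generality, the sections are independent in the fibre $(S/\mathfrak mS)\oplus\bar k^{r-2}$, and they span its quotient $\bar k^{r-2}$. After a change of basis over $R$, the first $r-2$ sections project to a basis of $R^{r-2}$, and the last is an element $\sigma\in S\setminus\mathfrak mS$. By Lemma 4(b),
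$$\widehat{\mathcal I}_{V,o}\cong S/R\sigma\cong I,$$
where $I$ has height $2$ and $R/I$ is regular.

In a normal domain, two ideals of height $\ge2$ that are isomorphic as modules are equal, because the isomorphism extends to an automorphism of their common reflexive hull $R$. Thus $\widehat{\mathcal I}_{V,o}=I$, and $V$ is smooth at $o$.

The closed set $\operatorname{Sing}V$ therefore contains no $(d-3)$-dimensional geometric component of $\operatorname{Sing}W$. Together with the bound on $W^\circ$, this proves
$$\dim\operatorname{Sing}V\le d-4.$$
By Serre's criterion, $V$ is geometrically normal.

### Step 4. The class of $V$, and connectedness

Compute $c_2(\mathcal E(u))$ on $W^\circ$ in two ways, using (1).

- By (10), it equals $[V]$.
- By (9), it equals $[Z]+m'h^2$ for an integer $m'=\binom r2u^2+O(u)$. The sheaf $\mathcal O_D$ contributes nothing, since $D$ has codimension $\ge3$ in $W$.

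Since $\dim\operatorname{Sing}W<d$, the restriction $\mathrm{CH}_d(W)\to\mathrm{CH}_d(W^\circ)$ is an isomorphism. Moreover, $[W]$ is an integral multiple of $h^{c-2}$. Pushing forward to $X$ gives
$$[V]=z+mh^c$$
for some integer $m$. This class has positive degree for $u\gg0$, so $V$ is nonempty.

The sheaves $\mathcal E$ and $\mathcal O_W$ are MCM, and $\dim W=d+2\ge3$. Since $r\geq 2$, Serre duality and Serre vanishing give, for $u\gg0$,
$$H^1\big(W,\mathcal E(u-a-ru)\big)=0,\qquad H^2\big(W,\mathcal O_W(-a-ru)\big)=0.$$
By (10), $H^1(W,\mathcal I_V)=0$. Hence $H^0(V,\mathcal O_V)=k$, and $V$ is geometrically connected. Being geometrically normal, it is geometrically integral.

This proves Theorem A for every admissible class, and completes the proof of Theorem D. $\square$
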